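\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\E}{{\mathbf E}}
\newcommand{\Zb}{{\mathbf Z}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\hcal}{\mathcal{H}}
\newcommand{\fcal}{\mathcal{F}}
\newcommand{\pcal}{\mathcal{P}}
\newcommand{\acal}{\mathcal{A}}
\newcommand{\kcal}{\mathcal{K}}
\newcommand{\scal}{\mathcal{S}}
\newcommand{\zcal}{\mathcal{Z}}
\newcommand{\Gbar}{\overline{\Gamma}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\title[Logarithmic Bergman kernels of random subvarieties]{Logarithmic Bergman kernels of random subvarieties and generalized Monge--Amp\`ere equations}
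\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the leading asymptotics of the logarithmic Bergman kernel when the sections vanish on so many random subvarieties that a positive proportion of the dimension is lost. The answer is the solution of an obstacle problem for a generalized Monge--Amp\`ere operator. As applications, we calculate the conditional expectation of zeros of Gaussian sections, and we show that hypersurfaces through a maximal number of random subvarieties converge to solutions of the $J$-equation and of related equations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a connected projective manifold of dimension $m$, and let $(L,h)$ be a positive Hermitian line bundle on $M$. We write $dd^c=\frac{i}{2\pi}\partial\bar\partial$, $\omega=c_1(L,h)$ and $\omega_v=\omega+dd^cv$. The metric $h$ and the volume form $dV=\omega^m/m!$ define an inner product on $H^0(M,L^k)$. For a subvariety $V$, let $\hcal_{k,V}$ be the space of sections vanishing on $V$. Its \emph{logarithmic Bergman kernel} is
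$$\rho_{k,V}(x)=\sum_i|s_i(x)|_h^2,$$
where $\{s_i\}$ is an orthonormal basis of $\hcal_{k,V}$. For empty $V$ it is asymptotic to $k^m$ \cite{Tian,Zel}.

\medskip

J.~Sun \cite{Sun} studied this kernel for a fixed submanifold $V$ and used it to calculate the expected zeros of a Gaussian section conditioned to vanish on $V$. Conditioning at finitely many points had been treated by Shiffman--Zelditch--Zhong \cite{SZZ}, and complete expansions were later obtained by Finski \cite{Fin}. In these works the condition removes $O(k^{m-1})$ dimensions, and it is felt only at distances of about $k^{-1/2}$ from $V$. A macroscopic effect appears for partial Bergman kernels \cite{RS,ZZ,CMN}, where $V$ is fixed and the order of vanishing grows with $k$.

\medskip

In this article the order of vanishing stays equal to one, and $V$ grows. A subvariety of codimension $r$ imposes about $k^{m-r}$ conditions, so we take about $k^r$ of them, chosen at random. They may have different dimensions and they may intersect.

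An \emph{ensemble} of codimension $r\geq1$ consists of a compact connected complex manifold $G$, a smooth nonnegative volume form $\nu$ on $G$, and a closed complex submanifold $\zcal\subset M\times G$ of codimension $r$. We denote the fibres of $\zcal$ by $V_g\subset M$ and $G_x\subset G$, and we require the following.
\begin{itemize}
\item[(E1)] The projection $\zcal\to M$ is a submersion.
\item[(E2)] For each $x$, the projection $\zcal\to G$ is a submersion at $(x,g)$ for almost every $g\in G_x$. The map $g\mapsto T_xV_g$ takes smooth measures on $G_x$ to absolutely continuous measures on the Grassmannian.
\end{itemize}
Examples are the linear sections of codimension $r$ in any projective embedding of $M$, and the points of $M$, each with any smooth law.

Fix finitely many ensembles $(G_a,\nu_a)$, of codimensions $r_a$. Let $V_k$ be the union of the $V_g$, where $g$ runs over independent Poisson processes on the $G_a$ with intensities $k^{r_a}\nu_a$. The mean current
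$$T=\sum_a\int_{G_a}[V_g]\,d\nu_a(g)$$
is a smooth closed form, in general of mixed degree. For a real $(1,1)$-form $\alpha$ put
$$P_T(\alpha)=\text{the component of bidegree $(m,m)$ of }\ e^{\alpha-T}.$$
For curves in a threefold this is $\alpha^3/6-T\wedge\alpha$. For surfaces in a fourfold it is $\alpha^4/24-T\wedge\alpha^2/2+T^2/2$. We call $\alpha$ \emph{admissible} if, on every complex subspace $W$ of every tangent space, the top degree part of $e^{\alpha-T}|_W$ is positive. Our main result is the following.

\begin{theo}\label{main1}
Suppose that $c_1(L)$ contains an admissible form, and let
$$u=\sup\{v\in C^\infty(M):\ v\leq0,\ \omega_v\text{ is admissible}\}.$$
Then $u$ is continuous and $\omega$-plurisubharmonic, and the following hold.
\begin{itemize}
\item[(i)] In probability, $\frac1k\log\rho_{k,V_k}\to u$ in $L^1(M)$ and $\sup_M(\frac1k\log\rho_{k,V_k}-u)_+\to0$.
\item[(ii)] In probability, $k^{-m}\rho_{k,V_k}dV\to\one_{\{u=0\}}P_T(\omega)$ weakly. The expectations converge in $L^1$.
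\item[(iii)] In the sense of Bedford--Taylor, $P_T(\omega_u)=\one_{\{u=0\}}P_T(\omega)$.
\end{itemize}
\end{theo}

There are thus two regimes. If $\omega$ is admissible, then $u=0$ and the kernel has density $P_T(\omega)$. If $\omega$ lies somewhere outside the closure of the admissible cone, a forbidden region $\{u<0\}$ appears. There the kernel is exponentially small, and $u$ solves the nonlinear equation $P_T(\omega_u)=0$.

Given $V_k$, let $s$ be the standard Gaussian section of $L^k$ conditioned to vanish on $V_k$. Let $[Z_s]$ be its zero current, and let $\Zb_k(\cdot|V_k)$ be the expectation of $[Z_s]$ with $V_k$ held fixed.

\begin{cor}\label{cor1}
Under the hypothesis of Theorem \ref{main1}, both $\frac1k\Zb_k(\cdot|V_k)$ and $\frac1k[Z_s]$ converge weakly to $\omega_u$, in probability.
\end{cor}

Next we impose as many subvarieties as possible. Let $V_{k,t}$ be defined with the intensities $tk^{r_a}\nu_a$, coupled so that it increases with $t$. Let $t_k$ be the first time at which $\hcal_{k,V_{k,t}}=0$, and let $\hcal_k^*$ be the last nonzero space. These objects do not involve $h$.

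\begin{theo}\label{main2}
Suppose that a K\"ahler form $\alpha\in c_1(L)$ solves $P_T(\alpha)=0$, and that the top degree part of $e^{\alpha-T}|_W$ is positive for every proper subspace $W$ of every tangent space. Then, in probability, $t_k\to1$ and
$$\tfrac1k[Z_s]\longrightarrow\alpha\qquad\text{weakly, uniformly in }s\in\hcal_k^*\setminus\{0\}.$$
\end{theo}

Several well-known equations have this form. Let $\chi$ be a positive multiple of the Fubini--Study form of a projective embedding of $M$. By Crofton's formula, every $T=\sum c_r\chi^r$ with $c_r\geq0$ is the mean current of unitarily invariant random linear sections.

\begin{cor}\label{cor2}
Let $m\geq2$. Let $S=\sum_{r=1}^ma_r\chi^r\neq0$ with $a_r\geq0$, and take $T=-\log(1-S)$.
\begin{itemize}
\item[(i)] The hypothesis of Theorem \ref{main1} holds if and only if $\int_Ye^\omega\wedge(1-S)>0$ for every subvariety $Y$ of positive dimension, including $M$.
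\item[(ii)] If this integral is positive for $Y\neq M$ and zero for $Y=M$, then the divisors of $\hcal_k^*$, divided by $k$, converge to the solution $\alpha\in c_1(L)$ of
\begin{equation}\label{gma}
\frac{\alpha^m}{m!}=\sum_{r=1}^ma_r\,\chi^r\wedge\frac{\alpha^{m-r}}{(m-r)!}.
\end{equation}
\end{itemize}
The same convergence holds for any solution $\alpha\in c_1(L)$ of the deformed Hermitian Yang--Mills equation $\sum\operatorname{arccot}\lambda_j=\vartheta\in(0,\pi/2]$, where the $\lambda_j$ are the eigenvalues of $\alpha$ relative to $\chi$. In that case one takes $T=-\log(\cos\chi-\cot\vartheta\,\sin\chi)$.
\end{cor}

For example, the $J$-equation $\alpha^m=mc\,\chi\wedge\alpha^{m-1}$ \cite{Don} corresponds to $T=\sum c^r\chi^r/r$. Its numerical criterion was conjectured by Lejmi--Sz\'ekelyhidi \cite{LS}, and it was established in work of G.~Chen \cite{Chen}, Datar--Pingali \cite{DP} and Song \cite{Song}. We use this criterion and do not reprove it. Theorem \ref{main1}, applied to a smooth subvariety $Y$, gives its intersection numbers a meaning: they are the leading coefficients of the number of sections on $Y$ that vanish on $V_k\cap Y$.

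\medskip

We now compare with the closest earlier work. For $T=0$, Berman \cite{B2} proved statements of the type (i)--(iii) for a metric $h$ with arbitrary curvature. He also conjectured a formula for the solution of the Calabi--Yau equation in terms of determinants at independent random points \cite[\S6.1]{B3}. Theorem \ref{main2} extends that picture to subvarieties of positive dimension, which are the source of the new equations.

The algebraic step of our proof is the Horace method \cite{HH,Hir}, developed for postulation problems such as those of \cite{CCG}. For translates of coordinate subspaces, $P_T$ is an independence polynomial and admissibility is Shearer's condition. In that case our lower and upper bounds for the dimension parallel the quantum Lov\'asz local lemma \cite{SMLM} and the proof of its sharpness \cite{HLSZ}. We take from Berman the local Morse inequality argument \cite{B1} and the use of plurisubharmonicity of determinants in many variables \cite{B3}. Equations with differential forms as coefficients, and the convexity of their cones, have been studied by Fang--Ma \cite{FM1,FM2}.

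We obtain no rate of convergence. If $c_1(L)$ contains no admissible form, the upper bounds of Propositions \ref{local} and \ref{limit} remain valid, but apart from Theorem \ref{main2} we do not identify the limit.

\medskip

The article is organized as follows. Section 2 contains the linear algebra of the admissible cone. Section 3 proves the key estimate, which concerns Poisson processes of affine subspaces in the Bargmann--Fock space. Section 4 transfers it to $M$ and finds the matching lower bound. Section 5 proves the theorems, and then the corollaries.

\section{The admissible cone and its geometry}

Let $E$ be a complex vector space with a positive $(1,1)$-form $\omega_0$. A \emph{simple} form is a product $\theta=\eta_1\wedge\cdots\wedge\eta_r$ with $r\geq1$, where $\eta_j=i\xi_j\wedge\bar\xi_j$ and the $\xi_j$ are independent linear forms. Its kernel is $B=\bigcap\ker\xi_j$. A \emph{strongly positive} form is a finite sum of simple forms, possibly of different degrees.

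Let $T$ be strongly positive. For a subspace $W\subset E$, let $p_W(\alpha,T)$ be the top degree part of $e^{\alpha-T}|_W$, with $p_{\{0\}}=1$. Put
$$\Gamma(T)=\{\alpha:\ p_W(\alpha,T)>0\text{ for all }W\}.$$
This is an open set of positive forms. We define $P_T^+(\alpha)$ to be $p_E(\alpha,T)$ on $\Gamma(T)$, and zero elsewhere. Since $\theta^2=0$, we have
\begin{equation}\label{affine}
p_W(\alpha,T+t\theta)=p_W(\alpha,T)-t\,\theta\wedge p_{W\cap B}(\alpha,T),
\end{equation}
where the last term is zero unless $W$ is transversal to $B$. When $r=1$, adding $t\theta$ to $T$ is the same as subtracting it from $\alpha$.

\begin{lem}\label{cone}
\begin{itemize}
\item[(a)] The closure $\Gbar(T)$ is the set where all $p_W\geq0$. On this set, no $p_W$ decreases when a strongly positive form is added to $\alpha-T$. All $p_W$ become positive when a positive $(1,1)$-form is added.
\item[(b)] The set $\Gamma(T)$ is convex, and $p_E$ vanishes on its boundary. Hence $P_T^+(\alpha)$ is continuous in $(\alpha,T)$ and nondecreasing in $\alpha$.
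\item[(c)] For $\delta>0$, we have $\Gbar(T')+\delta\omega_0\subset\Gamma(T)$ whenever $|T-T'|$ is small in terms of $\delta$.
\end{itemize}
\end{lem}

\begin{proof}
If $S$ is strongly positive, so is $e^S-1$. If $S$ is a positive $(1,1)$-form, then $e^S$ is strictly positive in every degree. Part (a) follows by expanding $e^{\alpha-T}\wedge e^S$.

For (c), write $e^{\alpha+\delta\omega_0-T}=e^{\alpha-T'}\wedge e^{\delta\omega_0+T'-T}$. Each power of $\omega_0$ is interior to the cone of strongly positive forms of its degree. So for $T'$ close to $T$, the second factor exceeds $\frac12e^{\delta\omega_0}$ in the strong sense, and (c) follows.

We prove (b) by induction on the number of simple summands of $T$, for all spaces $E$ at once. It is clear for $T=0$. Assume it for $T$, and let $\alpha\in\Gamma(T)$. Take $\eta=i\xi\wedge\bar\xi$ and $H=\ker\xi$, and for $W\not\subset H$ set
$$R_W^\eta(\alpha)=\frac{p_W(\alpha,T)}{\eta\wedge p_{W\cap H}(\alpha,T)}.$$
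By \eqref{affine} and the induction hypothesis, $\alpha-x\eta\in\Gamma(T)$ exactly when $x<R_E^\eta(\alpha)$. Therefore $R_E^\eta\leq R_W^\eta$. Since $\Gamma(T)$ is convex, $R_E^\eta$ is also concave.

Now let $\theta=\eta_1\wedge\cdots\wedge\eta_r$. Apply these two facts on the spaces $E_j=\ker\xi_1\cap\cdots\cap\ker\xi_{j-1}$, where $E_1=E$. For $W$ transversal to $B$ we get
$$\frac{p_W}{\theta\wedge p_{W\cap B}}=\prod_{j=1}^rR^{\eta_j}_{W\cap E_j}\ \geq\ \prod_{j=1}^rR^{\eta_j}_{E_j}=\frac{p_E}{\theta\wedge p_B}=:R.$$
So $\Gamma(T+\theta)=\{\alpha\in\Gamma(T):R(\alpha)>1\}$. This set is convex, because $R^{1/r}$ is a geometric mean of positive concave functions.

Let $\alpha$ be a boundary point of $\Gamma(T+\theta)$. If $\alpha\in\Gamma(T)$, then $R(\alpha)=1$, so $p_E(\alpha,T+\theta)=0$. Otherwise $\alpha\in\partial\Gamma(T)$, and $0\leq p_E(\alpha,T+\theta)=-\theta\wedge p_B(\alpha,T)\leq0$.
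\end{proof}

\section{Calculations in the Bargmann--Fock space}

On $\C^m$ let $\omega_0=dd^c\pi|z|^2$. We identify volume forms with numbers by means of Lebesgue measure. Let $\fcal$ be the space of entire functions with $\|f\|^2=\int|f|^2e^{-\pi|z|^2}<\infty$.

A \emph{flat} is a proper complex affine subspace. The flats of codimension $r$ form a manifold $\acal_r$, and we write them as $B+w$ with $B$ linear and $w\in B^\perp$. Let $\theta_B$ be the pull-back of the volume form of $B^\perp$ by the orthogonal projection. A finite measure $\tau$ on the union of the Grassmannians defines a translation invariant measure on flats and a strongly positive form,
$$\mu_\tau=d\tau(B)\,dw,\qquad T_\tau=\int\theta_B\,d\tau(B).$$
Let $\Lambda$ be the Poisson process with intensity $\mu_\tau$. Let $\fcal_\Lambda$ be the space of functions in $\fcal$ that vanish on all its flats, and put $K_\Lambda(z)=\sum|f_i(z)|^2e^{-\pi|z|^2}$ for an orthonormal basis $\{f_i\}$ of $\fcal_\Lambda$.

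\begin{theo}\label{fock}
If $\tau$ is absolutely continuous, then $\E K_\Lambda(0)\leq P^+_{T_\tau}(\omega_0)$.
\end{theo}

The proof has two parts. We first construct a periodic arrangement that works, and then show that a Poisson arrangement does at least as well.

\medskip

Let $\TT=\C/\Z[i]$ and let $A\subset\TT^m$ be an abelian subvariety, with tangent space $E$. We identify cohomology classes with constant forms. The tangent spaces of abelian subvarieties are the subspaces defined over $\mathbb Q(i)$. We call them \emph{rational}; they are dense in each Grassmannian of $E$.

A \emph{fibration} of codimension $r$ is a surjective homomorphism $\varpi=(\varpi_1,\dots,\varpi_r):A\to\TT^r$. Its fibres may be disconnected. Their class is the simple form $\eta_1\wedge\cdots\wedge\eta_r$, where $\eta_j$ is the pull-back of the area form by $\varpi_j$.

\begin{lem}\label{horace}
Let $\varpi^1,\dots,\varpi^q$ be fibrations of codimensions $r_a$ and classes $\theta_a$, and let $T=\sum t_a\theta_a$ with $t_a>0$. Suppose that $p_W(\alpha,T)<0$ for some $W\subset E$. For large $k$, choose $\lfloor t_ak^{r_a}\rfloor$ general fibres of each $\varpi^a$. Then their union lies in no effective divisor of class $\leq k\alpha$.
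\end{lem}

\begin{proof}
The effective divisors of class $\leq k\alpha$ form a projective family. So the conclusion is a Zariski open condition on the fibres, and it suffices to find one good choice. We use induction on $\dim A$, and then on $q$. If $q=0$, then $\alpha$ is not semipositive, and there are no such divisors.

Fibrations restrict to an abelian subvariety $A'$ as follows. Those that remain surjective are kept. The others have $\theta_a|_{A'}=0$ and are dropped. General fibres in $A$ cut out general fibres on any given translate of $A'$.

Suppose first that $p_W<0$ for a proper subspace $W$. We may take $W$ rational, tangent to $A'$. By induction, a divisor of class $\leq k\alpha$ containing a general configuration must contain a general translate of $A'$. This is impossible.

We may therefore assume that $p_W\geq0$ for all proper $W$, and that $p_E<0$. Increasing $\alpha$ slightly only strengthens the conclusion, so by Lemma \ref{cone}(a) we may assume $p_W>0$ for all proper $W$. Write $\varpi=\varpi^q$, $r=r_q$, $t=t_q$ and
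$$\theta_q=\theta=\eta_1\wedge\theta',\qquad T=T'+t\theta.$$
Let $H$ and $B$ be the kernels of $\eta_1$ and $\theta$. As $\theta|_H=0$, the forms $p_H$ and $p_B$ are the same for $T$ and for $T'$. Put $R=p_H/(\theta'\wedge p_B)$, which equals $1$ if $r=1$. By \eqref{affine},
$$p_E(\alpha-x\eta_1,T')=p_E(\alpha,T)+(t-xR)\,\theta\wedge p_B.$$
Fix $x<t/R$ so close to $t/R$ that this is negative. Fix $\lceil xk\rceil$ distinct fibres $F_i$ of $\varpi_1$.

We choose the fibres of $\varpi$ so that they force every $F_i$ into the divisor. If $r=1$, we include the $F_i$ themselves. If $r\geq2$, take $t'$ with $R<t'<t/x$. In each $F_i$ choose $\lfloor t'k^{r-1}\rfloor$ general fibres of $\varpi$. In total this uses fewer than $\lfloor tk^r\rfloor$ fibres. Each component of $F_i$ is a translate of an abelian subvariety tangent to $H$, on which $(\varpi_2,\dots,\varpi_r)$ is a fibration of class $\theta'$. Moreover
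$$p_H(\alpha,T'+t'\theta')=(R-t')\,\theta'\wedge p_B<0.$$
Take the fibres of the other fibrations general. By induction on the dimension, a divisor $D$ of class $\leq k\alpha$ containing the configuration contains every component of every $F_i$.

In both cases $D-\sum F_i$ is effective, of class $\leq k(\alpha-x\eta_1)$. It contains the chosen fibres of $\varpi^1,\dots,\varpi^{q-1}$, since none of their components lies in $\bigcup F_i$. This contradicts the induction on $q$.
\end{proof}

A periodic arrangement of flats has a finitely supported \emph{direction measure} $\tau_0$, which gives each direction $B$ the density of the corresponding set in $B^\perp$.

\begin{lem}\label{sampling}
Suppose that $\omega_0\notin\Gbar(T_\tau)$. Then there are periodic arrangements $\Lambda_0$, with direction measures as close to $\tau$ as we like in the weak topology, such that
\begin{equation}\label{samp}
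\|f\|^2\leq C_{\Lambda_0}\sum_{V\in\Lambda_0}\int_V|f|^2e^{-\pi|z|^2}
\end{equation}
for all polynomials $f$.
\end{lem}

\begin{proof}
Approximate $\tau$ by a measure supported on finitely many rational subspaces. Some $p_W$ is still negative. Each of these subspaces is tangent to the fibres of a fibration of $\TT^m$. Apply Lemma \ref{horace} with $\alpha=\omega_0$ and a large even $k$. Lift the configuration to $\C^m$ and dilate it by $\sqrt k$. This gives an arrangement $\Lambda_0$, periodic under the lattice $\Sigma=\sqrt k\,\Z[i]^m$, whose direction measure is close to $\tau$.

As $k$ is even, the operators $U_\gamma f(z)=e^{\pi z\cdot\bar\gamma-\pi|\gamma|^2/2}f(z-\gamma)$ form a representation of $\Sigma$. The divisor of an entire joint eigenfunction with unitary character descends to a divisor of class $k\omega_0$ on $\TT^m$. So no such eigenfunction vanishes on $\Lambda_0$. By normal families and the compactness of the character group, all such eigenfunctions satisfy \eqref{samp} with a uniform constant, both integrals being taken modulo $\Sigma$.

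Apply this to $f_c=\sum_\gamma c(\gamma)U_\gamma f$ and integrate over the characters $c$. Parseval's identity
$$\int|f_c(z)|^2e^{-\pi|z|^2}dc=\sum_\gamma|f(z-\gamma)|^2e^{-\pi|z-\gamma|^2}$$
gives \eqref{samp}.
\end{proof}

We also need an elementary coupling.

\begin{lem}\label{coupling}
Let $\kcal$ be a compact subset of a manifold, and let $\mu$ be a finite absolutely continuous measure on $\kcal$. Let $\kappa_n\to\infty$. For each $n$, consider $O(\kappa_n)$ independent random points of $\kcal$, with laws $\lambda_{n,i}$ in a fixed compact subset of $L^1(\kcal)$. Suppose that
$$\limsup_n\Big(\kappa_n^{-1}\sum_i\lambda_{n,i}-\mu\Big)_+(\kcal)\leq\epsilon.$$
Then for large $n$ they can be coupled with a Poisson process of intensity $\kappa_n\mu$ so that, on average, at most $2\epsilon\kappa_n$ of them lie outside the process.
\end{lem}

\begin{proof}
Choose a finite partition of $\kcal$ such that averaging the densities over the cells changes $\mu$, and every $\lambda_{n,i}$, by less than $\epsilon'$ in $L^1$. Passing to the averaged laws changes $O(\epsilon'\kappa_n)$ points on average. After that, given the numbers of points in the cells, both families consist of independent uniform points of those cells. We match as many as possible in each cell. The counts have variance $O(\kappa_n)$, so on average at most $(\epsilon+o(1))\kappa_n$ of the given points are unmatched. Take $\epsilon'$ small.
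\end{proof}

\begin{proof}[Proof of Theorem \ref{fock}]
Put $D=\E K_\Lambda(0)$ and $p=P^+_{T_\tau}(\omega_0)$, and fix a small $\epsilon>0$. Constants $C$ depend only on $m$ and the mass of $\tau$. Let $\Lambda'$ be an independent Poisson process of points with density $p+\epsilon$. Then $\Lambda\cup\Lambda'$ is a Poisson process, with absolutely continuous direction measure $\tilde\tau$. By Lemma \ref{cone}, $\omega_0\notin\Gbar(T_{\tilde\tau})$.

We will choose a small $\delta>0$, then an arrangement $\Lambda_0$ from Lemma \ref{sampling} for $\tilde\tau$, and finally let $n\to\infty$. Put $N=n^m/m!$ and $\B(s)=\{\pi|z|^2\leq sn\}$, so that $\B(1)$ has volume $N$. Let $\pcal$ be the space of polynomials of degree at most $(1-3\epsilon)n$, and let $N'=\dim\pcal$.

The part of degree $j$ of $\fcal$ has Bergman function $e^{-x}x^j/j!$, where $x=\pi|z|^2$. So Poisson tail bounds give $c=c(\epsilon)>0$ such that
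\begin{align}
|f-Qf|^2e^{-\pi|z|^2}&\leq e^{-cn}\|f\|^2&&(f\in\fcal,\ z\in\B(1-\epsilon)),\label{tail1}\\
|f|^2e^{-\pi|z|^2}&\leq e^{-c\pi|z|^2}\|f\|^2&&(f\in\pcal,\ z\notin\B(1-2\epsilon)).\label{tail2}
\end{align}
Here $Q$ is the orthogonal projection onto the polynomials of degree at most $n$.

\smallskip
\emph{Step 1: polynomials that are small on $\Lambda$.} Let $\Pi$ be the projection onto $\fcal_\Lambda$. By stationarity, the Berezin symbol $\E K_\Lambda(z)$ of $\E\Pi$ is constant. Hence $\E\Pi=D\cdot\mathrm{Id}$, and $\E\operatorname{tr}Q\Pi Q=(D+o(1))N$.

Let $U_0$ be the span of the eigenvectors of $Q\Pi Q$ with eigenvalue at least $\epsilon$. Every $g\in U_0$ equals $Qf$, where $f=\Pi(Q\Pi Q)^{-1}g\in\fcal_\Lambda$ and $\|f\|^2\leq\|g\|^2/\epsilon$. So for large $n$ the space $U=U_0\cap\pcal$ satisfies $\E\dim U\geq(D-C\epsilon)N$, and by \eqref{tail1}
\begin{equation}\label{small}
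|g|^2e^{-\pi|z|^2}\leq\epsilon^{-1}e^{-cn}\|g\|^2\qquad(g\in U,\ z\in\Lambda\cap\B(1-\epsilon)).
\end{equation}

\smallskip
\emph{Step 2: a large determinant on $\Lambda_0$.} For an orthonormal basis $\{e_i\}$ of $\pcal$ put
$$\Delta(z_1,\dots,z_{N'})=|\det e_i(z_j)|^2\prod_je^{-\pi|z_j|^2}.$$
By \eqref{samp} and \eqref{tail2}, every unit vector $g\in\pcal$ has $|g|^2e^{-\pi|z|^2}\geq c_0n^{-m}$ at some point of $\Lambda_0\cap\B(1-2\epsilon)$. Here $c_0>0$ is independent of $n$. Choose such points $z_j$ successively, each time using a unit vector that vanishes at the previous ones. Then $\Delta(z)\geq(c_0n^{-m})^{N'}$.

Assign each $z_j$ to a flat of $\Lambda_0$ containing it. Since $\Delta(z)\neq0$, a flat of codimension $r$ carries at most $(n+1)^{m-r}$ of the points.

\smallskip
\emph{Step 3: random displacement.} Move each flat $V\in\Lambda_0$, together with its points, by an affine map
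$$z\longmapsto z+\delta(X_Vz+\sqrt n\,y_V).$$
Here the pairs $(X_V,y_V)$ are independent and uniform in the unit ball of $\C^{m\times m}\times\C^m$. For small $\delta$ the new points $z_j'$ lie in $\B(1-\epsilon)$.

The function $\log|\det e_i(z_j')|^2$ is plurisubharmonic in the parameters, so its mean is at least its value at the origin. Also $\E|z_j'|^2\leq|z_j|^2+C\delta^2n$. Hence
\begin{equation}\label{lowerdet}
\E\log\Delta(z')\geq-C\delta^2nN-O(N\log n).
\end{equation}

\smallskip
\emph{Step 4: comparison with the Poisson process.} Dilate by $n^{-1/2}$. On $\acal_r$ the intensity of $\Lambda\cup\Lambda'$ becomes $n^r\mu_{\tilde\tau}$, and $n^{-r}$ times the counting measure of $\Lambda_0$ converges vaguely to $\mu_{\tau_0}$. The displacement becomes a Markov kernel $J_\delta$ that is independent of $n$. Let $\kcal\subset\acal_r$ be the compact set of flats meeting $\{\pi|z|^2\leq1\}$.

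The affine group acts transitively on $\acal_r$, and the displacement has a density on this group. So $J_\delta(V,\cdot)$ is absolutely continuous, and it depends continuously on $V$ in $L^1$. Consequently $J_\delta$ turns vague convergence into convergence in $L^1(\kcal)$. Since $\mu_{\tilde\tau}$ is absolutely continuous, we also have $\mu_{\tilde\tau}J_\delta\to\mu_{\tilde\tau}$ in $L^1(\kcal)$ as $\delta\to0$.

Choose $\delta$ so small that this last error is below $\epsilon/2$ and $\delta^2\leq c\epsilon$. Then choose $\Lambda_0$ such that $\mu_{\tau_0}J_\delta$ is within $\epsilon/2$ of $\mu_{\tilde\tau}J_\delta$ on $\kcal$. By Lemma \ref{coupling}, we can couple the displacements with $\Lambda\cup\Lambda'$ as follows: among the displaced flats of codimension $r$ that carry points, on average at most $2\epsilon n^r$ do not belong to $\Lambda\cup\Lambda'$. By Step 2, these exceptional flats carry on average at most $C\epsilon N$ points. The process $\Lambda'$ accounts on average for at most $(p+\epsilon)N$ points. All the other $z_j'$ lie on $\Lambda$.

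\smallskip
\emph{Step 5: conclusion.} Let $U'\subset U$ consist of the polynomials that vanish at every $z_j'$ not lying on $\Lambda$. Then $\E\dim U'\geq(D-p-C\epsilon)N$. The weighted evaluation map $\pcal\to\C^{N'}$ at the points $z_j'$ has norm at most $\sqrt{N'}$. By \eqref{small}, its restriction to $U'$ has norm at most $\sqrt{N'/\epsilon}\,e^{-cn/2}$. The product of its squared singular values is $\Delta(z')$, so
$$\log\Delta(z')\leq-cn\dim U'+O(N\log n).$$
Take expectations and compare with \eqref{lowerdet}. We get $c(D-p-C\epsilon)\leq C\delta^2\leq Cc\epsilon$. Now let $\epsilon\to0$.
\end{proof}

\section{Setting-up for the general case}

We return to $M$. The form $T$ is the sum of the fibre integrals of the $\nu_a$ along the submersions $\zcal_a\to M$, so it is smooth and closed. The next proof shows that it is strongly positive. We write $\Gamma_x=\Gamma(T(x))$.

\begin{prop}\label{local}
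Let $U\subset M$ be open, and let $h'$ be a smooth metric on $L|_U$ with positive curvature $\alpha$. Let $\beta_k$ be the Bergman function, with respect to $h'$ and $dV$, of the holomorphic sections of $L^k$ on $U$ that vanish on $V_k\cap U$. Then $k^{-m}\beta_k$ is locally bounded by a deterministic constant, and at every point of $U$
$$\limsup_{k\to\infty}\,k^{-m}\,\E\beta_k\,dV\leq P_T^+(\alpha).$$
\end{prop}

\begin{proof}
The local bound is the sub-mean value inequality on balls of radius $k^{-1/2}$. Fix $x\in U$. Choose coordinates $z$ centered at $x$ and a frame in which the weight of $h'$ is $\pi|z|^2+O(|z|^3)$. Multiplying $dV$ by a constant does not change $\beta_kdV$, so we may assume that $dV$ is Lebesgue measure at $x$.

Consider one ensemble, and a point $g_0\in G_x$ at which $\zcal\to G$ is a submersion. Near $(x,g_0)$, let $\zcal$ be defined by $F(z,g)=0$, with $F$ valued in $\C^r$. By (E1) we can use $b=F(0,g)$ as part of a coordinate system $g=(a,b)$. Then $G_x=\{b=0\}$ and
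$$F=b+A(a)z+O(|z|^2+|b||z|),\qquad\operatorname{rank}A(a)=r.$$
Write $\nu=\varrho(a,b)\,da\,db$, and substitute $z=\zeta/\sqrt k$ and $b=b'/\sqrt k$. Then $V_g$ converges to the flat $\{b'+A(a)\zeta=0\}$. The measure $k^r\nu$ converges to $\varrho(a,0)\,da\,db'$, in total variation on compact sets.

Up to a null set, each $G_x$ is a countable disjoint union of compact pieces lying in such charts. Summing over the pieces and the ensembles, we get a translation invariant measure $\mu_\tau$ on flats. By (E2), $\tau$ is absolutely continuous. On $\zcal$ we have $db=-A(a)dz$ along $z=0$. So a piece contributes the form $\int\varrho(a,0)A(a)^*(db)\,da$ both to the fibre integral $T(x)$ and to $T_\tau$. Thus $T_\tau=T(x)$, and in particular $\tau$ is finite.

Let $\Lambda$ be the Poisson process of intensity $\mu_\tau$. Let $\Lambda_j$ be its part coming from the first $j$ pieces and from $|b'|\leq j$. Let $K_j$ be the value at $0$ of the Bergman function of the holomorphic functions on $\{|\zeta|<j\}$ vanishing on $\Lambda_j$, with the Gaussian weight. By normal families, $K_j$ decreases to $K_\Lambda(0)$.

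Fix $j$. By the convergence in total variation, we may couple $V_k$ with $\Lambda_j$ so that, with probability tending to one, $V_k$ contains the subvarieties with the same parameters $(a,b')$ as $\Lambda_j$. On these events, rescale the extremal sections for $\beta_k(x)$. Any locally uniform limit vanishes on $\Lambda_j$ and has norm at most one on $\{|\zeta|<j\}$. Hence $\limsup k^{-m}\E\beta_k(x)\leq\E K_j$. Let $j\to\infty$ and apply Theorem \ref{fock}.
\end{proof}

An ensemble of codimension $r$ restricts to an ensemble on any submanifold $Y$ of dimension at least $r$, with mean current the restriction of the original one. Indeed (E1) is preserved by base change. Condition (E2) is preserved because almost every subspace is transversal to $T_xY$, and intersection with $T_xY$ is a dominant map of Grassmannians. Ensembles with $r>\dim Y$ can be discarded in an upper bound. So Proposition \ref{local} applies on $Y$, and this gives the lower bound on $M$.

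\begin{prop}\label{lower}
Suppose that $\alpha=\omega_v$ is admissible. Then
$$k^{-m}\,\E\dim\hcal_{k,V_k}\longrightarrow\mathrm{Vol}:=\int_Me^{\omega-T}.$$
Let $\rho^v_k$ be the Bergman function of $\hcal_{k,V_k}$ for the metric $he^{-v}$ and the volume form $dV$. Then $k^{-m}\rho_k^v\,dV\to P_T(\alpha)$ weakly, in probability.
\end{prop}

\begin{proof}
For almost every $g\in G_a$, the variety $V_g$ is smooth of codimension $r_a$, or empty. By semicontinuity in the connected family of smooth fibres, almost every $g$ satisfies
\begin{equation}\label{rank}
h^0(V_g,L^k)\leq Ck^{m-r_a}\qquad\text{for all }k\geq1,
\end{equation}
with $C$ independent of $g$.

Let $d_k(t,g)$ be the expected rank of the restriction map $\hcal_{k,V_{k,t}}\to H^0(V_g,L^k)$. This rank is the loss of dimension caused by adding $V_g$. The differentiation formula for Poisson processes \cite[Ch.~19]{LP} therefore gives
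$$\E\dim\hcal_{k,V_k}=h^0(M,L^k)-\sum_ak^{r_a}\int_0^1\!\!\int_{G_a}d_k(t,g)\,d\nu_a(g)\,dt.$$
The restricted sections vanish on $V_{k,t}\cap V_g$. By Lemma \ref{cone}(a), $\alpha|_{V_g}$ is admissible for $tT|_{V_g}$. Integrating Proposition \ref{local} over $V_g$, we find
$$\limsup_k\,k^{r_a-m}d_k(t,g)\leq\int_{V_g}e^{\alpha-tT}.$$
This is trivial if $V_g$ is finite. By \eqref{rank} and Fatou's lemma,
$$\liminf_k\,k^{-m}\E\dim\hcal_{k,V_k}\geq\int_Me^\alpha-\int_0^1\!\!\int_MT\wedge e^{\alpha-tT}dt=\int_Me^{\alpha-T}=\mathrm{Vol}.$$
The last equality holds because $T$ is closed.

On the other hand, $k^{-m}\E\rho^v_k\,dV$ is bounded, and by Proposition \ref{local} its upper limit is at most $P_T(\alpha)$ at every point. Its total mass is $k^{-m}\E\dim\hcal_{k,V_k}$. So it converges to $P_T(\alpha)$ in $L^1$.

Finally, let $f$ be continuous. By \eqref{rank}, adding one $V_g$ changes $k^{-m}\int f\rho_k^v\,dV$ by at most $Ck^{-r_a}\sup|f|$. The Poincar\'e inequality for Poisson processes \cite[Ch.~18]{LP} gives
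\begin{equation}\label{var}
\operatorname{Var}\Big(k^{-m}\int_Mf\rho_k^v\,dV\Big)\leq C\sum_ak^{r_a}k^{-2r_a}=O(1/k).
\end{equation}
This proves the convergence in probability. Note that \eqref{var} holds for every smooth $v$.
\end{proof}

\section{Calculations in the forbidden region}

We call an $\omega$-plurisubharmonic function $w$ a \emph{subsolution} if $\omega_q(x)\in\Gbar_x$ whenever a smooth function $q$ touches $w$ from above at $x$. The condition $\alpha\in\Gbar_x$ is closed in $(x,\alpha)$. So, as usual for viscosity subsolutions, the regularized supremum of a family of subsolutions that is bounded above is again a subsolution.

\begin{prop}\label{limit}
Every sequence of integers tending to infinity has a subsequence along which the following holds almost surely. Suppose that $s_k\in\hcal_{k,V_k}$ and that, along a further subsequence, $\frac1k\log|s_k|_h^2$ converges in $L^1$ to an $\omega$-plurisubharmonic function $w$. Then $w$ is a subsolution.
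\end{prop}

\begin{proof}
Fix a finite atlas with frames of $L$. Consider the countably many triples $(U',U,\alpha)$, where $U'\Subset U$ are rational balls in a chart and $\alpha$ is a constant positive form with rational coefficients such that $P_T^+(\alpha)=0$ on $U$. Let $\beta_k$ be as in Proposition \ref{local}, for a weight with curvature $\alpha$. It does not depend on the choice of this weight. That proposition gives $\E\int_{U'}\beta_k\,dV=o(k^m)$. Pass to a subsequence along which, almost surely, $\int_{U'}\beta_k\,dV=o(k^m)$ for all triples.

Suppose that $w$ fails to be a subsolution at $x$. In a chart, $s_k$ is a holomorphic function $f_k$, and $\frac1k\log|f_k|^2$ tends to a plurisubharmonic function $\psi$. Some smooth $q_0$ touches $\psi$ from above at $x$, with $0\leq dd^cq_0(x)\notin\Gbar_x$. Choose a rational $\alpha>dd^cq_0(x)$ that lies outside $\Gbar_y$ for all $y$ near $x$. Then there is a quadratic polynomial $q$ with $dd^cq=\alpha$ such that $\psi-q$ has a strict local maximum, equal to $0$, at $x$. So we can find a triple with $x\in U'$, and $\eta>0$, such that $\psi\leq q-4\eta$ on $\overline U\setminus U'$.

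By Hartogs' lemma, $|f_k|^2e^{-kq}\leq e^{-3\eta k}$ on $U\setminus U'$ for large $k$. By the sub-mean value inequality at $x$, the set $U'\cap\{\psi>q-\eta\}$ has positive measure. Hence $|f_k|^2e^{-kq}\geq e^{-2\eta k}$ on a set $E_k\subset U'$ whose measure is bounded below.

We use the Remez inequality \cite{BG}: a polynomial $g$ of degree at most $d$ satisfies $\sup_U|g|\leq(C|U|/|E|)^d\sup_E|g|$ for every measurable $E\subset U$ of positive measure. Apply it to the half of $E_k$ on which $|g|$ is smallest. This gives
$$\int_{E_k}|g|^2dV\geq C^{-d-1}\sup_U|g|^2.$$
So if $\gamma>0$ is small and $k$ is large, every function $f_kg$ with $\deg g\leq\gamma k$ has at least half of its weighted squared norm in $U'$. These functions vanish on $V_k$, and they form a space of dimension at least $(\gamma k)^m/m!$. Summing over an orthonormal basis of this space gives $\int_{U'}\beta_k\,dV\geq(\gamma k)^m/(2\,m!)$, a contradiction.
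\end{proof}

Let $\scal$ be the set of smooth functions $v$ such that $\omega_v$ is admissible. The next lemma adapts the regularization of B{\l}ocki--Ko{\l}odziej \cite{BK}. We use the following fact from that paper: for a plurisubharmonic function with zero Lelong numbers, the difference of its mollifications at scale $\sigma$ in two holomorphic coordinate systems tends to zero locally uniformly as $\sigma\to0$.

\begin{lem}\label{reg}
Suppose that $\scal\neq\emptyset$. Let $w\leq0$ be a bounded subsolution and let $0<\epsilon<1/2$. For small $\sigma>0$ there are $v_\sigma\in\scal$ with $w-C\epsilon\leq v_\sigma\leq0$, where $C$ is independent of $\epsilon$ and $\sigma$. At almost every $x\in\{w=0\}$, they satisfy $\omega_{v_\sigma}(x)\geq(1-2\epsilon)\omega(x)$ for all sufficiently small $\sigma$.
\end{lem}

\begin{proof}
Fix $v_0\in\scal$ with $v_0\leq0$, and $0<c\leq1$ such that $\omega_{v_0}-c\omega$ is admissible. Put $\delta=c\epsilon/4$. Take finitely many small coordinate balls $U_j'\Subset U_j$, centered at $x_j$, such that the $U_j'$ cover $M$. Let $\omega_j$ be the constant form $\omega(x_j)$. By Lemma \ref{cone}(c), we may assume that for $y,y'$ in a neighborhood of $\overline{U_j}$
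$$\Gbar_y+\delta\omega_j\subset\Gamma_{y'},\qquad2\omega_j\leq3\omega(y).$$
Write $\omega=dd^c\varphi_j$ there, and put $w_j=(w+\varphi_j)*\kappa_\sigma-\varphi_j$, where $\kappa_\sigma$ is a radial mollifier. Then $w\leq w_j\leq o(1)$ as $\sigma\to0$.

The set $\Gbar_{x_j}$ is closed and convex, consists of semipositive forms, and is stable under adding semipositive forms. It is therefore an intersection of half-spaces $\{\ell\geq b\}$ with $\ell$ positive definite. For each of them, $\ell(dd^c(w+\varphi_j)+\delta\omega_j)\geq b$ in the viscosity sense. Since $\ell\circ dd^c$ is a Laplacian with constant coefficients, this also holds in the sense of distributions, and hence after mollification. So $\omega_{w_j}+\delta\omega_j\in\Gbar_{x_j}$ on $U_j$, and therefore $\omega_{w_j}+3\delta\omega\in\Gbar_y$ at each $y\in U_j$.

Choose smooth functions $g_j\leq0$, equal to $0$ on $U_j'$ and to $-1$ near $\partial U_j$. Choose $0<\lambda\leq\epsilon$ with $\lambda\,dd^cg_j\geq-\delta\omega$. For small $\sigma$, the fact quoted above gives $|w_i-w_j|<\lambda/4$ on $U_i\cap U_j$. Let $\tilde w$ be the regularized maximum \cite[I.5.18]{Dem}, with parameter $\lambda/8$, of the functions $w_j+\lambda g_j$. It is smooth on $M$, and $w\leq\tilde w\leq\lambda$ for small $\sigma$.

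At each point, $\omega_{\tilde w}$ dominates a convex combination of the forms $\omega_{w_j}-\delta\omega$. By convexity, $\omega_{\tilde w}+4\delta\omega\in\Gbar_y$ at every $y$. Hence
$$v_\sigma=(1-\epsilon)\tilde w+\epsilon v_0-\lambda$$
belongs to $\scal$ and satisfies the required bounds.

Let $x\in\{w=0\}$ be a density point of this set. In a chart, the functions $\sigma^{-2}w(x+\sigma z)$ are nonpositive, uniformly quasi-plurisubharmonic, and tend to zero in measure. By compactness they tend to zero in $L^1_{loc}$. It follows that $dd^cw_j(x)\to0$. So $\omega_{v_\sigma}(x)\geq((1-\epsilon)(1-\delta)-o(1))\,\omega(x)$, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
The upper semicontinuous regularization $u^*$ is a bounded subsolution. Lemma \ref{reg} gives $u^*-C\epsilon\leq v_\sigma\leq u$. So $u=u^*$, and $u$ is a uniform limit of nonpositive elements of $\scal$. In particular it is continuous.

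If $w\leq0$ is any subsolution, Lemma \ref{reg} applied to $\max(w,v_0)$ shows that $w\leq u$. Put $K=\{u=0\}$. At points of $K$ the zero function touches $u$ from above, so $P_T^+(\omega)=P_T(\omega)$ on $K$.

\smallskip
\emph{Proof of (i).} Write $u_k=\frac1k\log\rho_{k,V_k}$. Fix nonpositive $v_j\in\scal$ tending uniformly to $u$. Every subsequence has a further subsequence along which, almost surely, Proposition \ref{limit} holds and the convergence in Proposition \ref{lower} holds for all $v_j$. It suffices to prove (i) along such a subsequence.

Suppose that $u_k(x_k)\geq u(x_k)+\epsilon$ infinitely often. Take unit sections $s_k\in\hcal_{k,V_k}$ with $|s_k(x_k)|_h^2=\rho_{k,V_k}(x_k)$. Since $|s_k|_h^2\leq Ck^m$, a subsequence of $\frac1k\log|s_k|_h^2$ converges in $L^1$ to some $w\leq0$. This limit is a subsolution, so $w\leq u$. That contradicts Hartogs' lemma. Hence $\sup(u_k-u)_+\to0$.

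Since $v_j\leq0$, the extremal characterization of the Bergman function gives $\rho_{k,V_k}\geq e^{kv_j}\rho_k^{v_j}$. The measure $P_T(\omega_{v_j})$ has full support. So every ball contains, for large $k$, a point where $\rho_k^{v_j}\geq1$, and there $u_k\geq v_j$.

It follows that the $\omega$-plurisubharmonic functions $u_k$ are relatively compact in $L^1$. By Hartogs' lemma, any limit $w$ satisfies $w\geq v_j$ at some point of every closed ball. As $w$ is upper semicontinuous, $w\geq v_j$ everywhere. Thus $w=u$.

\smallskip
\emph{Proof of (ii) and (iii).} The measures $P_T(\omega_{v_\sigma})$ given by Lemma \ref{reg}, for $w=u$, are positive and have mass $\mathrm{Vol}$. For a continuous $f\geq0$, Fatou's lemma and the monotonicity of $P_T^+$ give
$$\liminf_{\sigma\to0}\int_MfP_T(\omega_{v_\sigma})\geq\int_KfP_T^+((1-2\epsilon)\omega).$$
Here $|v_\sigma-u|\leq C\epsilon$, and the currents $\omega_v^j$ are continuous under uniform convergence \cite{BT}. Letting $\epsilon\to0$, we get
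\begin{equation}\label{mass}
P_T(\omega_u)\geq\one_KP_T(\omega),\qquad\int_KP_T(\omega)\leq\int_MP_T(\omega_u)=\mathrm{Vol}.
\end{equation}

The functions $k^{-m}\E\rho_{k,V_k}$ are uniformly bounded. By (i) they tend to zero outside $K$. By Proposition \ref{local}, the upper limit of $k^{-m}\E\rho_{k,V_k}dV$ is at most $P_T(\omega)$ on $K$. By Proposition \ref{lower}, the total mass tends to $\mathrm{Vol}$.

Together with \eqref{mass}, this forces $\int_KP_T(\omega)=\mathrm{Vol}$. Both (iii) and the $L^1$ convergence of the expectations follow. The convergence in probability follows from \eqref{var} with $v=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Write $\alpha=\omega_\psi$, and let $\Omega_j$ be the $(j,j)$-component of $e^{\alpha-T}$. Then $\Omega_m=0$, and $\Omega_j$ is strictly positive for $j<m$. Since $\alpha$ is K\"ahler and $P_T(\alpha)=0$, the form $T$ vanishes nowhere. Hence at every point
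\begin{equation}\label{deriv}
\frac{d}{dt}\Big|_{t=1}P_{tT}(\alpha)=-\sum_rT_r\wedge\Omega_{m-r}<0,
\end{equation}
where $T_r$ is the $(r,r)$-component of $T$. By \eqref{deriv} and Lemma \ref{cone}(a), $\alpha$ is admissible for $tT$ when $t<1$. So Proposition \ref{lower} gives $t_k>t$ with probability tending to one.

We claim that every subsolution $w$ for $T$ equals $\psi$ plus a constant. Let $\alpha'\in\Gbar_x$. By convexity $P_T\geq0$ on the segment from $\alpha(x)$ to $\alpha'$, and $P_T(\alpha)=0$. Therefore $(\alpha'-\alpha)\wedge\Omega_{m-1}\geq0$ at $x$. So $w-\psi$ is a viscosity subsolution of the linear elliptic equation $dd^cf\wedge\Omega_{m-1}=0$. It is upper semicontinuous on a compact connected manifold, so it is constant by the strong maximum principle.

Pass to a subsequence along which, almost surely, $\liminf t_k\geq1$ and Proposition \ref{limit} holds for $V_{k,t}$ for every rational $t>0$. Take any $s_k\in\hcal_k^*$ with $\sup|s_k|_h=1$. The functions $\frac1k\log|s_k|_h^2$ are relatively compact in $L^1$. Any limit $w$ is a subsolution for $tT$ for all rational $t<1$, and hence for $T$. By the claim and the Poincar\'e--Lelong formula, $\frac1k[Z_{s_k}]\to\alpha$.

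Finally, suppose that $t_k>t$ infinitely often, for a rational $t>1$. The same argument then shows that $\psi$ is a subsolution for $tT$. For $t$ close to $1$ this contradicts \eqref{deriv}. So $t_k\to1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
With probability tending to one, $\hcal_{k,V_k}\neq0$. Given $V_k$, the section $s$ is the standard Gaussian vector of this space. Wherever $\rho_{k,V_k}>0$, the ratio $|s|_h^2/\rho_{k,V_k}$ is a standard exponential variable. As in \cite{SZ}, the Poincar\'e--Lelong formula gives
$$\Zb_k(\cdot|V_k)=k\omega+dd^c\log\rho_{k,V_k}.$$
Moreover, the conditional mean of $\|\log|s|_h^2-\log\rho_{k,V_k}\|_{L^1}$ is a constant. Both assertions now follow from Theorem \ref{main1}(i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
The series $T=\sum_{j\geq1}S^j/j$ has nonnegative coefficients, and $e^{-T}=1-S$. So $P_T(\alpha)=0$ is equation \eqref{gma}.

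We use the theorem of Datar--Pingali \cite[Theorem 1.1]{DP}. Under the numerical assumptions of (ii), it states that \eqref{gma} has a unique K\"ahler solution $\alpha\in c_1(L)$ with $p_H(\alpha,T)>0$ for all hyperplanes $H$. On a subspace $W$ of dimension $j$,
$$p_W(\alpha,T)=\frac{\alpha^j}{j!}\Big(1-\sum_ra_r\,r!\,\sigma_r(W)\Big).$$
Here $\sigma_r(W)$ is the $r$-th elementary symmetric function of the eigenvalues of $\chi|_W$ relative to $\alpha|_W$. It increases with $W$, so $p_W>0$ for all proper $W$. Theorem \ref{main2} now gives (ii).

For (i), necessity follows by integrating an admissible form over $Y$. Conversely, increase $a_m$ until the integral over $M$ vanishes. This does not change the integrals over proper subvarieties. The solution of the new equation is admissible for the original $T$.

For the last assertion, the derivative of $-\log(\cos z-\cot\vartheta\,\sin z)$ is $y=\cot(\vartheta-z)$. It satisfies $y'=1+y^2$ and $y(0)\geq0$, so its Taylor coefficients are nonnegative. Let $\mu_i$ be the eigenvalues of $\alpha|_W$ relative to $\chi|_W$. Then $p_W(\alpha,T)$ is a positive multiple of $\sin(\vartheta-\sum\operatorname{arccot}\mu_i)$. This vanishes on the whole tangent space, and by interlacing it is positive on proper subspaces. Also $\alpha$ is K\"ahler, since each $\operatorname{arccot}\lambda_j<\pi/2$. So Theorem \ref{main2} applies.
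\end{proof}

\end{document}
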